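\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theo}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\AGL}{\mathrm{AGL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{The subgroup growth of finitely presented soluble groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $s_n(\Gamma)$ be the number of subgroups of index at most $n$ in a group $\Gamma$. We prove that a finitely presented soluble group with $r\geq1$ relators satisfies $s_n(\Gamma)\leq 2^{200\sqrt{rn}}$, which is optimal apart from the constant. The main tool is a Golod--Shafarevich inequality with coefficients in an arbitrary finite irreducible module.
\end{abstract}
\maketitle

Let $\Gamma$ be a finitely generated group. We write $s_n(\Gamma)$ for the number of its subgroups of index at most $n$, and $d(\Gamma)$ for its minimal number of generators. If $\Gamma$ is soluble, then $s_n(\Gamma)$ grows at most exponentially \cite{Mann}, and $C_p\wr\Z$ shows that exponential growth occurs. For finitely presented soluble groups there are stronger restrictions. Wilson \cite{Wilson} proved that in such a group the subgroups $H$ of index $n$ satisfy $d(H/H')=\mathcal{O}(\sqrt n)$. Segal and Shalev \cite{SS} showed that there are at most $c^{\sqrt n}$ \emph{subnormal} subgroups of index at most $n$, and that this order of growth is attained by metabelian groups. This left open the problem whether the bound $c^{\sqrt n}$ holds for all subgroups; we refer to \cite{LS} for background. We show that it does.

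Call a subgroup of finite index \emph{cosoluble} if the permutation group induced on its cosets is soluble.

\begin{Theo}
\label{thm:Main}
Let $\Gamma$ be a group having a finite presentation with $r\geq1$ relators. If $\Gamma$ is soluble, then
\[
s_n(\Gamma)\leq 2^{200\sqrt{rn}}\qquad\mbox{for all }n\geq1.
\]
If $\Gamma$ is amenable, then it has at most $2^{C\sqrt{rn}}$ cosoluble subgroups of index at most $n$, where $C$ is an absolute constant.
\end{Theo}

Neither the derived length nor the number of generators enters the bound. We deduce it from the following result, which extends Wilson's inequality from abelian quotients to all finite soluble quotients.

\begin{Theo}
\label{thm:Gen}
Let $\Gamma$ be a group having a finite presentation with $r\geq1$ relators, let $H$ be a subgroup of index $n$, and let $G$ be a finite soluble quotient of $H$. Then $d(G)<2\sqrt{rn}+3$ if $\Gamma$ is soluble, and $d(G)<30000\sqrt{rn}+2$ if $\Gamma$ is amenable.
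\end{Theo}

For soluble $\Gamma$ this bounds the number of topological generators of the profinite completion of $H$. We make no claim about $d(H)$ itself.

A finite soluble group needs many generators when some irreducible module $V$ occurs often as a complemented chief factor. One can apply the classical Golod--Shafarevich inequality to the kernel of $V$, but this multiplies the number of relators by the index of the kernel, which is not bounded in terms of $\dim V$. Our main step is to avoid this loss. For a group $K$ and a finite irreducible $\F_pK$-module $V$ with kernel $N$, let $h(K,V)$ be the dimension of the image of the restriction map
\[
Z^1(K,V)\to\Hom(N,V).
\]
Equivalently, $h(K,V)=\dim H^1(K,V)-\dim H^1(K/N,V)$. All dimensions and tensor products are taken over $\F_p$.

\begin{Theo}
\label{thm:GS}
Let $K$ be a group having a finite presentation with $r\geq1$ relators, and let $V$ be a finite irreducible $\F_pK$-module with kernel $N$.
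\begin{enumerate}
\item If $h(K,V)>(2\sqrt r+1)\dim V$, then $N$ maps onto an infinite torsion subgroup of a pro-$p$ group.
\item If $h(K,V)\geq30000\sqrt r\dim V$, then some subgroup of $N$ has an infinite quotient with Kazhdan's property {\rm(T)}.
\end{enumerate}
\end{Theo}

For trivial $V$ these statements are known with better constants. The first is due to Wilson \cite{Wilson}, following Golod \cite{Golod}, and the second to Ershov \cite{Ershov}. Refinements of the Golod--Shafarevich inequality which exploit the action of an involution were found by Koch and Venkov \cite{KV} and by Schoof \cite{Schoof}. We make the methods of Golod, Wilson and Ershov available for arbitrary $V$ by means of a twisted form of the Magnus expansion. For a graded algebra $B=\bigoplus_{j\geq0}B_j$ with $B_0=\F_p$, put $\widehat B=\prod_{j\geq0}B_j$, and let $U(B)$ be the group of elements of $\widehat B$ with constant term $1$.

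\begin{Prop}
\label{prop:Algebra}
Let $K$, $r$, $V$, $N$ be as in Theorem~\ref{thm:GS}, put $v=\dim V$, and let $1\leq h\leq h(K,V)$. Then there are a graded algebra $B=\F_p\langle y_1,\ldots,y_h\rangle/J$ and a homomorphism $\varphi:N\to U(B)$ with the following properties.
\begin{enumerate}
\item The ideal $J$ is generated by homogeneous elements of degree at least $2$, at most $rv^j$ of which have degree $j$.
\item The linear terms of the elements $\varphi(g)$, $g\in N$, span $B_1$.
\end{enumerate}
\end{Prop}

The proof of Theorem~\ref{thm:Main} also shows that the largest possible growth is always caused by a single prime. Put $d_p(H)=\dim\Hom(H,\F_p)$.

\begin{Prop}
\label{prop:Prime}
Let $\Gamma$ be a finitely presented soluble group. Then $\log s_n(\Gamma)=o(\sqrt n)$ if and only if for each fixed prime $p$ we have $d_p(H)=o\big(\sqrt{(\Gamma:H)}\big)$ as the index of $H$ tends to infinity.
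\end{Prop}

We finish with two examples. The first is a variant of Baumslag's group \cite{Baumslag}, in the spirit of the examples in \cite{SS}. It shows that Theorem~\ref{thm:Main} has the correct dependence on both $r$ and $n$.

\begin{Prop}
\label{prop:Sharp}
For each $k\geq1$ there is a finitely presented metabelian group $\Gamma$ with $r=2k^2+2k+1$ relators such that $s_n(\Gamma)\geq2^{\sqrt{rn}/13}$ for all $n\geq32$.
\end{Prop}

The second shows that Theorems~\ref{thm:Main} and \ref{thm:Gen} are not formal consequences of Wilson's inequality. Here generators and commutator subgroups are understood topologically, and $s_n$ counts open subgroups.

\begin{Prop}
\label{prop:Profinite}
There is a $2$-generated metabelian profinite group $G$ in which every open subgroup $H$ satisfies $d(H/H')\leq\sqrt{(G:H)}+1$, while $d(H)\geq(G:H)$ for infinitely many $H$, and $s_n(G)\geq n^{\sqrt n/2-1}$ for infinitely many $n$.
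\end{Prop}

\section{Preliminary reductions}
\label{sec:Red}

\begin{Lem}
\label{Lem:Maximal}
Let $K$ be a finitely generated group such that $d(G)\leq d$ for all finite soluble quotients $G$ of $K$. Then the number of cosoluble maximal subgroups of index $q$ in $K$ is at most
\[
2^{2d(\log_2q)^2}\leq2^{10d\sqrt q}.
\]
\end{Lem}
\begin{proof}
A primitive soluble permutation group has prime power degree $q=p^k$ and is permutation isomorphic to a subgroup of $\AGL_k(p)$. Each of the subgroups in question is therefore the stabilizer of $0$ for some homomorphism $K\to\AGL_k(p)$ with soluble image. There are finitely many such homomorphisms, so they all factor through one finite soluble quotient of $K$. Hence their number is at most $|\AGL_k(p)|^d\leq q^{(k+1)d}$. It remains to note that $k+1\leq2\log_2q$ and $(\log_2q)^2\leq5\sqrt q$.
\end{proof}

The next statement is contained in the work of Gasch\"utz \cite{Gaschutz}. We include the short proof.

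\begin{Lem}
\label{Lem:Gaschutz}
Let $K$ be a finitely generated group with a finite soluble quotient $G$, and suppose that $d=d(G)\geq2$. Then there are a prime $p$ and an irreducible $\F_pG$-module $V$ such that $h(K,V)>(d-2)\dim V$.
\end{Lem}
\begin{proof}
Inflating cocycles shows that $h(K,V)\geq h(G,V)$. We may therefore assume that $K=G$, and that all proper quotients of $G$ can be generated by $d-1$ elements. Let $V$ be a minimal normal subgroup of $G$. It is an irreducible $\F_pG$-module for some $p$; put $v=\dim V$.

Fix a generating $(d-1)$-tuple of $G/V$. Each of its $|V|^{d-1}$ lifts generates a proper subgroup $L$ of $G$ with $LV=G$. Then $L\cap V$ is normal in $G$, hence trivial. So $L$ is a complement of $V$, and it contains only one lift of the tuple. Since complements correspond to cocycles, we get $\dim Z^1(G/V,V)=(d-1)v$. The projection $G=V\rtimes L\to V$ is a further cocycle, which does not vanish on $V$. Thus $\dim Z^1(G,V)>(d-1)v$.

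The cocycles vanishing on $C_G(V)$ form the space $Z^1(\bar G,V)$, where $\bar G=G/C_G(V)$. It suffices to show that $H^1(\bar G,V)=0$, for then this space has dimension at most $v$. We may assume that $\bar G\neq1$. Let $M$ be a minimal normal subgroup of $\bar G$. As $V$ is faithful and irreducible, $V^M=0$. In particular the prime power $|M|$ is coprime to $p$, so that $H^1(M,V)=0$. The inflation-restriction sequence now gives $H^1(\bar G,V)=0$.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{thm:Gen} from Theorem~\ref{thm:GS}]
By the Reidemeister--Schreier theorem, $H$ has a finite presentation with $rn$ relators. Let $V$ be a finite irreducible $\F_pH$-module. Its kernel has finite index in $H$ and is therefore finitely generated. Finitely generated soluble torsion groups are finite, so for soluble $\Gamma$ the first part of Theorem~\ref{thm:GS} yields
\[
h(H,V)\leq(2\sqrt{rn}+1)\dim V.
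\]
Amenable groups with property (T) are finite, so for amenable $\Gamma$ the second part yields $h(H,V)<30000\sqrt{rn}\dim V$. In both cases Lemma~\ref{Lem:Gaschutz} completes the proof.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{thm:Main} from Theorem~\ref{thm:Gen}]
As in \cite{Mann}, we count maximal chains. Put $D=5\sqrt r$ in the soluble case and $D=30002\sqrt r$ in the amenable case. Every finite soluble quotient of a subgroup of index $m$ then needs at most $D\sqrt m$ generators.

Let $H$ be a cosoluble subgroup of index at most $n$, and choose a chain
\[
\Gamma=K_0>K_1>\dots>K_l=H
\]
in which each term is maximal in the preceding one. All terms contain the core of $H$ in $\Gamma$, so $K_i$ is cosoluble in $K_{i-1}$. Write $q_i=(K_{i-1}:K_i)$ and $m_i=q_1\cdots q_i$. Given $K_{i-1}$ and $q_i$, Lemma~\ref{Lem:Maximal} leaves at most
\[
2^{10D\sqrt{m_{i-1}}\sqrt{q_i}}=2^{10D\sqrt{m_i}}
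\]
choices for $K_i$. From $m_i\leq2^{i-l}n$ we obtain
\begin{equation}
\label{eq:Geometric}
\sum_{i=1}^l\sqrt{m_i}\leq\frac{\sqrt n}{1-2^{-1/2}}<\frac72\sqrt n.
\end{equation}
Hence each sequence $(q_1,\ldots,q_l)$ belongs to at most $2^{35D\sqrt n}$ chains.

The sum of $(q_1\cdots q_l)^{-2}$ over all finite sequences of integers $q_i\geq2$ equals $(2-\zeta(2))^{-1}<3$. Consequently fewer than $3n^2$ sequences have product at most $n$. Since $3n^2\leq2^{5\sqrt n}$, there are at most $2^{40D\sqrt n}$ subgroups $H$, as required.
\end{proof}

The conclusions for soluble groups remain true if $\Gamma$ is only of type $FP_2$, with $r$ the number of generators of a relation module. Indeed, lifting these generators to relators gives a finitely presented group which maps onto $\Gamma$ with perfect kernel. This kernel is killed by every homomorphism to a pro-$p$ group, so in the deduction of Theorem~\ref{thm:Gen} we may apply Theorem~\ref{thm:GS}(1) to the preimage of $H$.

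\section{Proof of Proposition~\ref{prop:Algebra}}

Write $K=\langle x_1,\ldots,x_m\mid w_1,\ldots,w_r\rangle$, and let $F$ be the free group on the $x_i$. We regard $K$-modules as $F$-modules, and cocycles on $K$ as cocycles on $F$. Let $T=\F_p\langle y_1,\ldots,y_h\rangle$ be the free associative algebra, with all $y_k$ in degree $1$. Choose $z_1,\ldots,z_h\in Z^1(K,V)$ whose restrictions to $N$ are linearly independent, and put
\[
z(g)=\sum_{k=1}^hz_k(g)\otimes y_k\in V\otimes T_1.
\]

For a non-zero graded quotient $B$ of $T$ consider the associative algebra
\[
A(B)=\prod_{j\geq0}V^{\otimes j}\otimes B_j,\qquad
(u\otimes b)(u'\otimes b')=(u\otimes u')\otimes bb'.
\]
Let $K$ act diagonally on $V^{\otimes j}$ and trivially on $B_j$. This is an action by algebra automorphisms, and it preserves the group $A^1(B)$ of elements with constant term $1$. Define a homomorphism
\[
F\to A^1(T)\rtimes K,\qquad x_i\mapsto\big(1+z(x_i),\,x_i\big),
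\]
and denote the first coordinate of the image of $f\in F$ by
\[
c(f)=1+c_1(f)+c_2(f)+\cdots,\qquad c_j(f)\in V^{\otimes j}\otimes T_j.
\]
Then
\begin{equation}
\label{eq:Cocycle}
c(fg)=c(f)\cdot f\big(c(g)\big)\qquad(f,g\in F).
\end{equation}
Taking terms of degree $1$ in (\ref{eq:Cocycle}), we see that $c_1$ is a cocycle. It agrees with $z$ on the generators, so $c_1=z$. In particular $c_1(w_i)=0$ for all $i$.

For each $j\geq2$ choose a basis $e_{j,1},\ldots,e_{j,v^j}$ of $V^{\otimes j}$, and expand
\[
c_j(w_i)=\sum_{\alpha=1}^{v^j}e_{j,\alpha}\otimes f_{i,j,\alpha},\qquad f_{i,j,\alpha}\in T_j.
\]
Let $J$ be the ideal generated by all $f_{i,j,\alpha}$, and put $B=T/J$. Then the first property holds.

The natural map $A(T)\to A(B)$ is a $K$-equivariant homomorphism of algebras, and it sends each $c(w_i)$ to $1$. The resulting homomorphism $F\to A^1(B)\rtimes K$ therefore kills all relators, so $c$ induces a map $K\to A^1(B)$ satisfying (\ref{eq:Cocycle}). As $N$ acts trivially on $A(B)$, the restriction of this map to $N$ is a homomorphism.

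Now fix a non-zero linear form $\lambda:V\to\F_p$. The maps $\lambda^{\otimes j}\otimes\mathrm{id}$ combine to a homomorphism of algebras $A(B)\to\widehat B$. Let $\varphi:N\to U(B)$ be its composition with $c|_N$. The linear term of $\varphi(g)$ is
\[
\sum_{k=1}^h\lambda\big(z_k(g)\big)y_k.
\]
Suppose that these elements do not span $B_1=T_1$. Then some non-trivial linear combination $z'$ of the $z_k$ satisfies $z'(N)\subseteq\ker\lambda$. For $g\in N$ and $f\in K$ the cocycle identity gives $z'(fgf^{-1})=fz'(g)$. Thus $z'(N)$ spans a proper submodule of $V$, which must be zero. This contradicts the choice of the $z_k$, and the second property follows.

\section{Proof of Theorem~\ref{thm:GS}}

We use the theorem of Golod and Shafarevich \cite{GS} in the following form. Suppose that a graded algebra over a field is given by $h$ generators of degree $1$ and by homogeneous relations of degree at least $2$, of which $r_j$ have degree $j$. If $1-ht+\sum_{j\geq2}r_jt^j<0$ for some $t\in(0,1)$, then the algebra has infinite dimension.

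Let $v$, $h$, $B$, $\varphi$ be as in Proposition~\ref{prop:Algebra}. Fix $g_1,\ldots,g_h\in N$ such that the linear terms of the $\varphi(g_k)$ form a basis of $B_1$. We say that $g\in N$ has \emph{depth at least $k$} if $\varphi(g)-1$ has no terms of degree less than $k$. Products of commutators have depth at least $2$, and double commutators have depth at least $3$. Since $\varphi(g^{p^e})-1=(\varphi(g)-1)^{p^e}$, a $p^e$-th power has depth at least $p^e$.

\begin{Lem}
\label{Lem:Kill}
Let $u_1,u_2,\ldots$ be a finite or infinite sequence in $N$, where $u_i$ has depth at least $k_i\geq2$. Suppose that for some $t\in(0,1/v)$ we have
\begin{equation}
\label{eq:GS}
1-ht+\frac{rv^2t^2}{1-vt}+\sum_i\frac{t^{k_i}}{1-t}<0.
\end{equation}
Then there is a homomorphism from $N$ to a pro-$p$ group which kills all $u_i$, and under which $\langle g_1,\ldots,g_h\rangle$ has infinite image.
\end{Lem}
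\begin{proof}
Let $B'$ be the quotient of $B$ by the ideal generated by all homogeneous components of the elements $\varphi(u_i)-1$. Each $u_i$ contributes at most one relation in each degree $j\geq k_i$, so $B'$ has infinite dimension by (\ref{eq:GS}). The group $U(B')$ is a pro-$p$ group, and the induced homomorphism $\varphi':N\to U(B')$ kills all $u_i$.

The linear terms of the elements $\varphi'(g_k)-1$ span $B'_1$. For every $j$, these elements therefore generate $B'/\bigoplus_{i>j}B'_i$ as an algebra with $1$. Hence the image of $\langle g_1,\ldots,g_h\rangle$ spans each of these quotients as a vector space. Their dimensions are unbounded, so the image is infinite.
\end{proof}

To prove the first part of the theorem, take $h=h(K,V)$ and $t=\frac{1}{(1+\sqrt r)v}$. Then
\[
1-ht+\frac{rv^2t^2}{1-vt}=\frac{2\sqrt r+1-h/v}{1+\sqrt r}<0.
\]
Enumerate the elements of $N$ as $f_1,f_2,\ldots$, and put $u_i=f_i^{p^{e_i}}$. If the positive integers $e_i$ are chosen large enough, (\ref{eq:GS}) holds with $k_i=p^{e_i}$. The image of $N$ under the homomorphism of Lemma~\ref{Lem:Kill} is then an infinite torsion group.

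For the second part we need groups with property (T) and few relators. We use a variant of the Kac--Moody--Steinberg groups of \cite{EJ}, which were applied for the same purpose in \cite{Ershov}. The proof rests on the following criterion of Ershov and Jaikin-Zapirain \cite{EJ}, which improves a result of Dymara and Januszkiewicz \cite{DJ}. Let a group be generated by finite subgroups $H_1,\ldots,H_m$, and write $P_i$ for the average over $H_i$. Suppose that there is $\epsilon<\frac1{m-1}$ such that, for all $i\neq j$, we have $\|P_iP_j\|\leq\epsilon$ in every unitary representation of $\langle H_i,H_j\rangle$ without non-zero invariant vectors. Then the group has property (T).

\begin{Lem}
\label{Lem:Kazhdan}
Let $p$ be a prime and $h=100\ell$, where $\ell$ is a positive integer. There is a group with property {\rm(T)} defined by $h$ generators, at most $h^2/200+1288h$ relators which are $p$-th powers or products of commutators, and at most $h^3/100$ relators which are double commutators.
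\end{Lem}
\begin{proof}
Let $S$ be the set of $\ell\times\ell$ matrices over $\F_p$ of rank at most $13$, so that $|S|\leq p^{26\ell}$. Choose a space of matrices $\mathcal C$ which is maximal subject to $\mathcal C\cap S=\{0\}$. As $S$ is closed under scalar multiplication, every matrix lies in $\mathcal C+S$. Hence the annihilator $\mathcal C^\perp$ with respect to the entrywise pairing has dimension at most $26\ell$.

Divide the generators into sets $X_1,\ldots,X_{100}$ of size $\ell$, each identified with $\{1,\ldots,\ell\}$, and impose the relators
\begin{enumerate}
\item $a^p$ for $a\in X_i$, and $[a,a']$ for each unordered pair of distinct $a,a'\in X_i$;
\item $[[a,b],c]$ for $i<j$, $a\in X_i$, $b\in X_j$ and $c\in X_i\cup X_j$;
\item $\prod_{a\in X_i,\,b\in X_j}[a,b]^{\gamma_{ab}}$ for $i<j$ and $\gamma$ in a fixed basis of $\mathcal C^\perp$, with exponents lifted to $\Z$.
\end{enumerate}
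There are $4950$ pairs $i<j$. The numbers of relators of the three kinds are therefore at most $h+h^2/200$, $9900\ell^3\leq h^3/100$ and $4950\cdot26\ell=1287h$, respectively.

Put $H_i=\langle X_i\rangle$, and let $i<j$. The group $\langle H_i,H_j\rangle$ is nilpotent of class at most $2$ and generated by finitely many elements of order dividing $p$, so it is finite. It thus suffices to estimate $\|P_iP_j\|$ in a non-trivial irreducible representation. There the commutators $[a,b]$ act as scalars $\omega^{\beta_{ab}}$, where $\omega$ is a fixed primitive $p$-th root of unity. The relators of the third kind show that $\beta\in\mathcal C$.

If $\beta=0$, the representation is one-dimensional, and $P_iP_j=0$. Otherwise $\beta$ has rank at least $14$. For $x\in\F_p^\ell$ put $g_x=\prod_{a\in X_i}a^{x_a}$, so that $P_i=p^{-\ell}\sum_xg_x$. If $x^{T}\beta\neq0$, then $g_x$ maps the vectors fixed by $H_j$ to vectors on which $H_j$ acts by a non-trivial character, whence $P_jg_xP_j=0$. It follows that
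\[
\|P_iP_j\|^2=\|P_jP_iP_j\|\leq p^{-\mathrm{rank}\,\beta}\leq2^{-14}.
\]
The criterion applies with $\epsilon=\frac1{128}<\frac1{99}$.
\end{proof}

Now suppose that $h(K,V)\geq30000\sqrt r\,v$. Apply Proposition~\ref{prop:Algebra} with a multiple $h$ of $100$ satisfying $20000\sqrt r\,v\leq h\leq h(K,V)$. Let the $u_i$ be the relators of Lemma~\ref{Lem:Kazhdan}, evaluated at $g_1,\ldots,g_h$, with $k_i=3$ for the double commutators and $k_i=2$ for the others. Put $t=2/h$. Then $t\leq vt\leq10^{-4}$ and $rv^2t^2\leq10^{-8}$, while
\[
\sum_it^{k_i}\leq\Big(\frac{h^2}{200}+1288h\Big)\frac4{h^2}+\frac{h^3}{100}\cdot\frac8{h^3}=\frac1{10}+\frac{5152}h<0.36.
\]
Since $1-ht=-1$, inequality (\ref{eq:GS}) holds. By Lemma~\ref{Lem:Kill}, the group $\langle g_1,\ldots,g_h\rangle$ has an infinite quotient which is also a quotient of the group in Lemma~\ref{Lem:Kazhdan}. This quotient has property (T), and the proof of Theorem~\ref{thm:GS} is complete.

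\section{Proof of Proposition~\ref{prop:Prime}}

If $H$ has index $m$, then counting its normal subgroups of index $p$ gives $s_{pm}(\Gamma)\geq p^{d_p(H)-1}$. The condition is therefore necessary.

Conversely, assume that it holds, and let $\epsilon>0$. Let $D=5\sqrt r$ be as in Section~\ref{sec:Red}, and choose an integer $Q$ such that $2D(\log_2q)^2\leq\epsilon\sqrt q$ for all $q>Q$. Consider a subgroup $K$ of index $m$ in $\Gamma$. For $q>Q$, Theorem~\ref{thm:Gen} and Lemma~\ref{Lem:Maximal} show that $K$ has at most $2^{\epsilon\sqrt{mq}}$ maximal subgroups of index $q$.

Next consider a subgroup of index $q\leq Q$ in $K$, and let $L$ be its core in $K$. Then $K/L$ is soluble of order dividing $Q!$. So $L$ is reached from $K$ in at most $\log_2Q!$ steps, each of which passes to a normal subgroup of prime index at most $Q$. All groups involved have index between $m$ and $Q!\,m$ in $\Gamma$. By assumption there are $2^{o(\sqrt m)}$ choices at each step, uniformly in $K$. Moreover, the number of subgroups of $K/L$ is bounded in terms of $Q$.

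Hence there is a constant $C_\epsilon\geq1$ such that, for all $m$ and $q$, every subgroup of index $m$ has at most $C_\epsilon2^{\epsilon\sqrt{mq}}$ maximal subgroups of index $q$. The chains considered in Section~\ref{sec:Red} have length at most $\log_2n$. Counting them again by means of (\ref{eq:Geometric}), we obtain
\[
s_n(\Gamma)\leq3n^2\,C_\epsilon^{\log_2n}\,2^{7\epsilon\sqrt n/2}.
\]
As $\epsilon$ was arbitrary, $\log s_n(\Gamma)=o(\sqrt n)$.

\section{Two examples}

We first prove Proposition~\ref{prop:Sharp}. Let $\Gamma$ be generated by $a_1,\ldots,a_k,\sigma,\tau$, subject to the $r=2k^2+2k+1$ relations
\[
[\sigma,\tau]=1,\quad a_i^2=1,\quad a_i^\sigma=a_ia_i^\tau,\quad[a_i,a_j]=1,\quad[a_i,a_j^\tau]=1\qquad(1\leq i,j\leq k).
\]
That $\Gamma$ is metabelian follows from Baumslag's argument. Write $a_{i,u}=a_i^{\tau^u}$, so that $a_{i,u}^\sigma=a_{i,u}a_{i,u+1}$. Suppose that $a_{i,u}$ and $a_{j,u'}$ commute for all $i,j$ whenever $|u-u'|\leq m$; the relations give this for $m=1$. Conjugating $[a_{i,0},a_{j,m}]=1$ by $\sigma$ shows that $a_{i,0}a_{i,1}$ commutes with $a_{j,m}a_{j,m+1}$. Among these four elements all pairs other than $a_{i,0},a_{j,m+1}$ are known to commute, so this pair commutes as well. By induction, the $a_{i,u}$ generate an abelian group $M$. It is normalized by $\tau$ and satisfies $M^\sigma\leq M$. The ascending union $\bigcup_{j\geq0}M^{\sigma^{-j}}$ is therefore an abelian normal subgroup of $\Gamma$ with abelian quotient.

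Let $q\geq4$ be a power of $2$, and put
\[
R=\F_2[x]\Big/\Big(\frac{x^q-x}{x(x+1)}\Big).
\]
This ring has dimension $q-2$. It is a product of subfields of $\F_q$, in none of which $x$ equals $0$ or $1$, so $x^{q-1}=(1+x)^{q-1}=1$ in $R$. The group $\Gamma$ maps onto $R^k\rtimes\Z^2$, where $\tau$ acts as $x$ and $\sigma$ as $1+x$. The subgroup $R^k\times(q-1)\Z^2$ has index $(q-1)^2$, and it has at least $2^{k(q-2)}$ subgroups of index $2$.

Given $n\geq32$, choose $q$ with $2q^2\leq n<8q^2$. Since $r\leq5k^2$, we obtain
\[
\log_2s_n(\Gamma)\geq k(q-2)\geq\frac{kq}2\geq\sqrt{\frac r5}\cdot\sqrt{\frac n{32}}>\frac{\sqrt{rn}}{13}.
\]

We turn to Proposition~\ref{prop:Profinite}. For each odd prime $p$ choose a generator $\lambda_p$ of $\F_p^\times$, and put $A_p=\F_p[x]/(x^{p-1}-\lambda_p)$. If a root of $x^{p-1}-\lambda_p$ has multiplicative order $e$, then $e/\gcd(e,p-1)=p-1$, and so $e=(p-1)^2$. Thus $x^k-1$ is a unit of $A_p$ unless $(p-1)^2$ divides $k$. Let $A=\prod_pA_p$ and $G=A\rtimes\widehat{\Z}$, where $1\in\widehat\Z$ acts as multiplication by $x$. This element together with $(1,1,\ldots)\in A$ generates $G$.

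Let $H$ be an open subgroup, and let $k\widehat\Z$ be its image in $\widehat\Z$, so that $k\leq(G:H)$. We have $H\cap A=\prod_pH_p$ with $H_p\leq A_p$. The group $H/H'$ is generated by one element together with a homomorphic image of
\[
\prod_pH_p/(x^k-1)H_p.
\]
The factor at $p$ is trivial unless $(p-1)^2$ divides $k$, and then it has dimension at most $p-1\leq\sqrt k$. As the factors have coprime orders, $d(H/H')\leq\sqrt{(G:H)}+1$.

On the other hand, the subgroup $H=A\rtimes(p-1)\widehat\Z$ has index $p-1$ and maps onto $A_p\rtimes\F_p^\times$, where $\F_p^\times$ acts by scalars. For every subspace $W$ of $A_p$ the set $W\rtimes\F_p^\times$ is a subgroup. Any $d$ elements lie in such a subgroup with $\dim W\leq d$, so $d(H)\geq p-1=(G:H)$. Finally, the hyperplanes $W$ give at least $p^{p-2}$ subgroups of index $p$ in $H$. For $n=p^2$ we conclude that $s_n(G)\geq p^{p-2}=n^{\sqrt n/2-1}$.

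\end{document}
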